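# Limit sets of reflection groups have bounded dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W$ be a finitely generated discrete reflection group of a complete simply connected Riemannian manifold with sectional curvature $-\kappa^2\le K\le -1$. We bound the topological dimension of the limit set of $W$ in terms of $\kappa$ alone, with no assumption on the dimension of the manifold or the covolume of $W$. This extends the Vinberg–Prokhorov–Khovanskii theorem on the absence of reflection lattices in high dimension to infinite covolume and variable curvature. For right-angled groups in real hyperbolic spaces we obtain the sharp bound $7$.

## 1. Introduction

Throughout, $M$ is a complete simply connected Riemannian manifold with $-\kappa^2\le K\le-1$, and $W$ is a finitely generated discrete group of isometries generated by reflections in hypersurfaces. Thus $(M,W)$ is a Riemannian Coxeter manifold in the sense of Alekseevsky, Kriegl, Losik and Michor [AKLM]. We write $\Lambda\subset\partial M$ for the limit set, $\dim$ for covering dimension, and $\operatorname{vcd}$ for virtual cohomological dimension.

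### Known results

The classification problem recalled in [AKLM] is open even for $M=\mathbb H^n$. The main general restriction concerns lattices, for which $\Lambda=S^{n-1}$.

- For cocompact $W$, Vinberg [V] proved $n\le29$. For finite covolume, Prokhorov [Pr] and Khovanskii [Kh] proved $n\le995$.
- Guo and Zheng [GZ] lowered $995$ to $81$. Computer-assisted work of Kolpakov [Ko2] gives $57$, and $17$ in the cocompact case.
- Right-angled lattices exist up to $n=8$, and cocompact ones exactly up to $n=4$ [PV]. Kolpakov [Ko1] proved that $8$ is the maximum.
- A word-hyperbolic Coxeter group that is a virtual Poincaré duality group has dimension at most $61$ [JŚ]. Le [Le] proved a relative analogue.

All these results use that the chamber is a polytope, at least homologically. Moussong [Mo] conjectured that this is unnecessary, that is, that word-hyperbolic Coxeter groups have bounded $\operatorname{vcd}$. Januszkiewicz and Świątkowski [JŚ] disproved this with right-angled examples; see also [O]. So the combinatorial conditions for hyperbolicity give no bound in infinite covolume. To my knowledge no bound was known for geometric reflection groups either, even for convex cocompact right-angled groups in $\mathbb H^n$.

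### New results

**Theorem 1.** *Put*
$$
D=\begin{cases}
6\lceil45\kappa^2\rceil+233&\text{in general},\\
\lceil 8\kappa^2\rceil-1&\text{if $W$ is right-angled},\\
\lceil 4\kappa^2\rceil&\text{if $W$ is right-angled and has no parabolic elements}.
\end{cases}
$$
*Let $r$ be the largest rank of a free abelian subgroup of $W$. Then*
$$\dim\Lambda\le D\qquad\text{and}\qquad \operatorname{vcd}W\le\max(D+1,r).$$

**Corollary 2.** *For every $n$, the limit set of a finitely generated discrete reflection group of $\mathbb H^n$ has dimension at most $503$. For right-angled groups the bound is $7$, which is attained. For convex cocompact right-angled groups the dimension is at most $4$.*

The value $7$ is attained by the right-angled lattice in $\mathbb H^8$ from [PV].

Theorem 1 also shows that Moussong's conjecture is true for reflection groups of manifolds with fixed pinching. A word-hyperbolic group with $\operatorname{vcd}=d$ can be a discrete reflection group of $M$ only if $\kappa^2>(d-240)/270$, however large $\dim M$ is.

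Finite generation is needed for the bound on $\dim\Lambda$. The reflections in $O^+(n,1;\mathbb Z)$ generate an infinite normal subgroup of a lattice, so their limit set is $S^{n-1}$.

The general constant is not optimized, and for lattices in $\mathbb H^n$ it is weaker than those of [GZ, Ko2]. By Borcherds' example [Bor], $503$ cannot be replaced by a number below $20$. I do not know whether $4$ can be replaced by $3$.

### Method

We attach a finite simplicial complex to the walls of a chamber. Nonzero homology in high degree allows us to pass to links many times. Each time we project a base point to a farthest wall. The upper curvature bound then forces the remaining walls close to the base point. The lower curvature bound forces their Coxeter diagram to be sparse, and a sparse diagram supports no homology in high degree.

Projection to a farthest wall goes back to Nikulin [N]; see also Bogachev [Bog]. Kolpakov [Ko1] iterated it for right-angled polytopes of finite volume, and Lemma 3 is a variable-curvature form of his projection lemma. Induction by links and deletions is a standard tool for simplicial complexes. Section 5 is in the spirit of [BM] and [D, Ch. 8], but allows cusps.

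## 2. Two comparison lemmas

We use the following standard facts ([AKLM, §§2–3], [D, Ch. 10]). The mirrors of $W$ form a locally finite family of complete totally geodesic hypersurfaces. Each bounds two convex half-spaces. The group $W$ acts simply transitively on the chambers.

Fix a closed chamber $C$ and an interior point $o$. The set $S$ of reflections in the walls of $C$ makes $(W,S)$ a Coxeter system, and $S$ is finite because $W$ is finitely generated. For $s\in S$, let $H_s$ be its mirror and $\rho_s$ the signed distance from $H_s$, positive at $o$. Then $wC\subset\{\rho_s\ge0\}$ if and only if $\ell(sw)>\ell(w)$, where $\ell$ is word length. Writing $W_T=\langle T\rangle$ for $T\subset S$, we get
$$
C=\bigcap_{s\in S}\{\rho_s\ge0\},\qquad W_TC\subset\{\rho_u\ge0\}\quad(u\in S\setminus T). \tag{1}
$$

Let $m_{st}$ be the order of $st$, and put $B_{st}=-\cos(\pi/m_{st})$. Thus $B_{ss}=1$, and $B_{st}=-1$ if $m_{st}=\infty$. On $H_s\cap H_t$ we have $\langle\nabla\rho_s,\nabla\rho_t\rangle=B_{st}$.

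The *diagram* has node set $S$ and an edge labelled $m_{st}$ whenever $3\le m_{st}\le\infty$. Subsets of $S$ carry the induced diagram. Two subsets are *orthogonal* if they are disjoint and no edge joins them. A subset $T$ is *spherical* if $W_T$ is finite. The group is *right-angled* if all edges have label $\infty$.

The nearest-point projection $\pi_s x$ of $x$ to $H_s$ is the midpoint of $x$ and $sx$. By (1), $\pi_s(C)\subset C$.

On $\{\rho_s\ge0\}$, Riccati comparison [EH] gives
$$
\tanh\rho_s\,(g-d\rho_s^2)\le\operatorname{Hess}\rho_s\le\kappa\tanh(\kappa\rho_s)\,(g-d\rho_s^2).
$$
So $\rho_s$ is convex on $C$. The functions $V_s=\sinh\rho_s$ and $U_s=\sinh\kappa\rho_s$ satisfy
$$
V_s''\ge V_s,\qquad U_s''\le\kappa^2U_s \tag{2}
$$
along unit speed geodesics in $C$. For $x\in C$ put
$$c_s(x)=\coth^2\rho_s(x)\in(1,\infty].$$
This is large when $x$ is close to $H_s$.

**Lemma 3.** *Let $a,t\in S$ be distinct and commute. If $x\in C$ and $c_t(x)\ge c_a(x)$, then $c_t(\pi_ax)\ge c_a(x)+1$.*

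*Proof.* Put $d=\rho_a(x)$. The case $d=0$ is trivial. The function $V_t$ is $a$-invariant, so its derivative normal to $H_a$ vanishes. Applying (2) along the segment from $\pi_ax$ to $x$ gives
$$V_t(\pi_ax)\cosh d\le V_t(x)\le\sinh d.$$
Hence $c_t(\pi_ax)=1+V_t(\pi_ax)^{-2}\ge1+\coth^2d$. ∎

The next lemma plays the role of a Margulis lemma that does not depend on the dimension.

**Lemma 4.** *For $x\in C$ and $z\in[0,\infty)^S$,*
$$\Big(\sum_s z_sU_s(x)\Big)^2\ge -z^{\mathsf T}Bz.$$

*Proof.* Put $\psi_{st}=\kappa^{-2}\langle\nabla U_s,\nabla U_t\rangle-U_sU_t$. Then $\psi_{ss}=1$ and
$$
0\le\kappa^{-2}\Big|\sum_s z_s\nabla U_s\Big|^2=\sum_{s,t}z_sz_t\psi_{st}+\Big(\sum_s z_sU_s\Big)^2.
$$
It therefore suffices to prove $\psi_{st}\le B_{st}$ on $C$ for $s\ne t$.

Parametrize the segment from $\pi_sx$ to $x$ by arc length $\tau$. Along it,
$$
\psi_{st}=\kappa^{-1}\cosh(\kappa\tau)\,U_t'-\sinh(\kappa\tau)\,U_t,\qquad
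\psi_{st}'=\kappa^{-1}\cosh(\kappa\tau)\,(U_t''-\kappa^2U_t)\le0.
$$
So $\psi_{st}(x)\le\psi_{st}(\pi_sx)$, and likewise for $\pi_t$.

Form the alternating projections $x_1=\pi_sx$, $x_2=\pi_tx_1$, $x_3=\pi_sx_2,\dots$, and put $d_i=d(x_i,x_{i+1})$. Then $\psi_{st}(x)\le\psi_{st}(x_i)$ for all $i$. If $\sum d_i<\infty$, the points $x_i$ converge to a point of $H_s\cap H_t$. There $\psi_{st}=B_{st}$, and we are done.

Otherwise all $d_i$ are positive and $\limsup d_i/d_{i-1}\ge1$. Take $i\ge2$, say with $x_i\in H_s$. The segment from $x_i$ to $x_{i-1}$ has length $d_{i-1}$ and initial direction $\nabla\rho_s$. Along it the convex function $\rho_t$ goes from $d_i$ to $0$. Hence $\langle\nabla\rho_s,\nabla\rho_t\rangle\le-d_i/d_{i-1}$ at $x_i$, and
$$\psi_{st}(x_i)=\cosh(\kappa d_i)\langle\nabla\rho_s,\nabla\rho_t\rangle\le-d_i/d_{i-1}.$$
Thus $\psi_{st}(x)\le-1\le B_{st}$. ∎

**Lemma 5.** *Let $x\in C$ and $A\subset S$.*

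1. *If $A$ consists of a node and five of its neighbours, then $\min_{s\in A}c_s(x)\le45\kappa^2$.*
2. *If $A$ consists of a node and two nodes joined to it by $\infty$-edges, then $\min_{s\in A}c_s(x)\le8\kappa^2$.*
3. *If $A$ is a triangle of $\infty$-edges, then $\min_{s\in A}c_s(x)\le4\kappa^2$.*

*Proof.* Suppose $z\ge0$ is supported in $A$, with $\sum z_s=p$ and $z^{\mathsf T}Bz\le-q<0$. By Lemma 4, some $s\in A$ has $U_s(x)^2\ge q/p^2$. Since $\tanh\kappa\rho\le\kappa\tanh\rho$,
$$c_s(x)\le\kappa^2\coth^2(\kappa\rho_s(x))\le\kappa^2(1+p^2/q).$$
Listing the central node first, take $z=(7,3,3,3,3,3)$, $(3,2,2)$ and $(1,1,1)$. These give $(p,q)=(22,11)$, $(7,7)$ and $(3,3)$. Larger labels and additional edges only decrease $z^{\mathsf T}Bz$. ∎

## 3. The complex of walls

Let $\overline M=M\cup\partial M$ be the visual compactification; bars denote closures in it. The fixed set of a reflection in $\overline M$ is the closure of its mirror. Its complement consists of two *open half-spaces*. Their closures, the *closed half-spaces*, are star-shaped about each of their points in $M$. In particular, $\overline C$ is the intersection of the closed half-spaces that contain $o$ and are bounded by the $\overline H_s$.

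Define a simplicial complex on $S$, and compact sets $F_T$, by
$$
L=\{T\subset S:\ W_T\text{ fixes a point of }\overline M\},\qquad F_T=\overline C\cap\bigcap_{s\in T}\overline H_s .
$$
A *missing face* is a minimal subset of $S$ that is not in $L$.

**Lemma 6.**

1. *If $T$ is spherical, then $T\in L$ and $F_T$ is nonempty and contractible.*
2. *If $T\in L$ is not spherical, then $W_T$ has exactly one fixed point $\xi\in\overline M$. Moreover $\xi\in\Lambda$ and $F_T=\{\xi\}$.*
3. *If $T\in L$, then the submatrix $B_T$ is positive semidefinite.*
4. *The union of two orthogonal faces is a face.*
5. *A set orthogonal to a non-spherical set is a face.*
6. *The diagram of a missing face is connected, has at most $10$ nodes, and has diameter at most $8$.*

*Proof.* (1) The circumcentre of $W_To$ is fixed by $W_T$. It lies in every closed convex set containing this orbit, so it lies in $C$ by equation (1). The set $F_T$ is star-shaped about it.

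(2) The infinite discrete group $W_T$ fixes no point of $M$. If it fixed two ideal points, the line joining them would lie in every $H_s$ with $s\in T$. So the fixed point $\xi$ is unique. Each $s\in T$ fixes a ray to $\xi$, and hence preserves the horospheres at $\xi$. The unbounded orbit $W_To$ lies on one such horosphere, so it accumulates at $\xi$. Thus $\xi\in\Lambda$, and $\xi\in\overline C$ by equation (1).

(3) This is standard for spherical $T$. Otherwise let $x$ tend to $\xi$ along the ray from $o$, which lies in $C$. Since $K\le-1$, we have $\rho_s(x)\to0$ for $s\in T$. Lemma 4 gives $z^{\mathsf T}B_Tz\ge0$ for $z\ge0$. The off-diagonal entries are nonpositive, so this holds for all $z$.

(4) If both faces are spherical, so is their union. Otherwise one of the two groups has a unique fixed point. The other group commutes with it and therefore fixes that point.

(5) Let $A$ be non-spherical and choose $w_i\in W_A$ with $w_io\to\xi\in\partial M$. An isometry $h$ commuting with $W_A$ satisfies $d(hw_io,w_io)=d(ho,o)$, so it fixes $\xi$.

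(6) A missing face $Q$ is connected by part (4). Assume $|Q|\ge3$.

Suppose that $B_Q$ is positive semidefinite. As $Q$ is not spherical, it is affine, and $W_Q$ has a normal subgroup $Z\cong\mathbb Z^{|Q|-1}$. By the argument for part (5), $Z$ fixes each of its limit points. If it had two, it would act properly on a line, which is impossible in rank at least $2$. So $Z$ has exactly one limit point, and $W_Q$ fixes it. This contradicts $Q\notin L$.

Hence $B_Q$ is not positive semidefinite, while all its proper principal submatrices are, by part (3). It is also nonsingular: otherwise we could add a kernel vector to a vector of negative square so as to make one coordinate vanish. The connected Coxeter diagrams with these properties are the hyperbolic simplex diagrams, classified in [H, §§6.8–6.9]. They have at most $10$ nodes, and none of the three with $10$ nodes is a path. ∎

## 4. The vanishing theorem

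For $J\in L$ and $T\subset S\setminus J$, put
$$L(J,T)=\{A\subset T:\ J\cup A\in L\}.$$
This family includes the full subcomplexes $L_T=L(\varnothing,T)$ and the links $\operatorname{lk}J=L(J,S\setminus J)$.

**Theorem 7.** *Over every field, $\widetilde H_j(L(J,T))=0$ for all $J,T$ and all $j>D$.*

### 4.1 Positions and moves

Fix a field. A *position of degree* $j\ge0$ is a pair $(J,T)$ such that $\widetilde H_j(L(J,T))\ne0$ and $T$ is inclusion-minimal with this property. We must show that every position has degree at most $D$. Distances and valences in a position refer to the diagram of $J\cup T$.

**Lemma 8.** *Let $(J,T)$ be a position of degree $j$.*

1. *The set $J$ is spherical, and $|T|\ge j+2$.*
2. *Every $t\in T$ belongs to a missing face of $L$ contained in $J\cup T$.*
3. *If $j\ge1$, then for every $t\in T$ there is a position $(J\cup\{t\},T')$ of degree $j-1$ with $T'\subset T\setminus\{t\}$.*

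*Proof.* If $J$ were not spherical, Lemma 6(2) would make $L(J,T)$ a full simplex, possibly empty. This has no reduced homology in degrees $\ge0$. A nonzero reduced $j$-cycle needs at least $j+2$ vertices. This proves (1).

If (2) failed for $t$, then $L(J,T)$ would be a cone with apex $t$.

By minimality, each $t\in T$ is a vertex of $L(J,T)$. The Mayer–Vietoris sequence for its star and its deletion contains
$$
\widetilde H_j\big(L(J,T\setminus\{t\})\big)\to\widetilde H_j\big(L(J,T)\big)\to\widetilde H_{j-1}\big(L(J\cup\{t\},T\setminus\{t\})\big).
$$
The first group vanishes by minimality, so the last does not. Shrinking $T\setminus\{t\}$ gives (3). ∎

We call the step in (3) a *move*, and say that $t$ is *played*. We may choose $t$, but we have no control over $T'$. Under moves, $J$ grows, while $T$ and $J\cup T$ can only shrink.

To *enclose* a node $a\in J\cup T$ *with radius* $R$ means the following. As long as some node of the current $T$ is within distance $R$ of $a$, play one nearest to $a$. If $a\in T$, then $a$ is played first.

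**Lemma 9.** *If the degree is at least $2R+3$, enclosure ends after at most $2R+2$ moves. In the resulting position and all later ones, no node of $T$ is within distance $R$ of $a$.*

*Proof.* Each played node is joined to $a$ by a path of length at most $R$ whose other nodes are already in $J$. After $2R+3$ moves we would thus have a spherical diagram $J$ with $2R+3$ nodes within distance $R$ of $a$. But a connected spherical diagram is a path with at most one extra node attached, so its balls of radius $R$ have at most $2R+2$ nodes. The last assertion holds because moves do not decrease distances. ∎

### 4.2 Sparse positions

**Proposition 10.** *Let $(J_0,T_0)$ be a position in which every node of $T_0$ has valence at most $4$. Then its degree is at most $239$.*

*Proof.* Suppose the degree is at least $240$. We choose a non-spherical set $A\subset J_0\cup T_0$ and perform several enclosures in turn, skipping any node that has already left $J\cup T$. Write $\partial A$ for the set of nodes of $(J_0\cup T_0)\setminus A$ adjacent to $A$.

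*Case 1: some node has valence at least $4$.* Let $A$ consist of this node and four of its neighbours. Then $A$ is not spherical. Enclose each node of $A\cap J_0$ with radius $9$, at a cost of at most $20$ moves each. Enclose each node of $\partial A$ adjacent to $A\cap T_0$ with radius $8$, at a cost of at most $18$ moves each.

The central node accounts for at most $20$ moves, because it has no neighbour in $\partial A$ if it lies in $T_0$. Each of the other four accounts for at most $\max(20,3\cdot18)=54$ moves. The total is at most $236$.

*Case 2: all valences are at most $3$.* Let $A$ be a missing face in $J_0\cup T_0$, which exists by Lemma 8. It is non-spherical and connected, and $|A|\le10$. Hence
$$|\partial A|\le3|A|-2(|A|-1)\le12.$$
Enclose each node of $\partial A$ with radius $8$. This takes at most $216$ moves.

In both cases the degree stays large enough for every use of Lemma 9. The final position $(J,T)$ has degree $j\ge4$ in Case 1 and $j\ge24$ in Case 2. So in both cases $j>|A|-2$.

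Let $Q\subset J\cup T$ be a missing face. If $Q$ met $\partial A$, then by Lemma 6(6) it would lie within the enclosure radius of an enclosed node. This would give $Q\subset J$, which is impossible since $J\in L$. Thus $Q\cap\partial A=\varnothing$.

By Lemma 6(5), $Q$ is not orthogonal to $A$, so it meets $A$. Since $Q$ is connected and avoids $\partial A$, we get $Q\subset A$. Lemma 8(2) now gives $T\subset A$, and Lemma 8(1) gives $j\le|A|-2$. This is a contradiction. ∎

### 4.3 Proof of Theorem 7 in general

Put $m=\lceil45\kappa^2\rceil-1$, so that $D=6m+239$. Suppose there is a position of degree at least $6m+240$.

Call a node of $J\cup T$ *active* if it lies in $T$ or is adjacent to a node of $T$. The set of active nodes can only shrink under moves. Start with $x=o$ and repeat the following round $m$ times:

1. Choose an active node $a$ with $c_a(x)$ minimal.
2. Enclose $a$ with radius $2$.
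3. Replace $x$ by $\pi_ax$.

A round takes at most six moves. After the enclosure, every active node is at distance at least $2$ from $a$, so it differs from $a$ and commutes with it. By Lemma 3, each round raises the minimum of $c_s(x)$ over active nodes by at least $1$.

After $m$ rounds the degree is at least $240$, and every active node satisfies $c_s(x)>m+1\ge45\kappa^2$. A node of $T$ and all its neighbours in $J\cup T$ are active. By Lemma 5(1), every node of $T$ therefore has valence at most $4$. This contradicts Proposition 10. ∎

### 4.4 The right-angled cases

Let $W$ be right-angled. In a position of degree at least $1$, Lemma 8(3) and (1) show that $J\cup\{t\}$ is spherical for every $t\in T$. Hence $T$ is orthogonal to $J$, and $L(J,T)=L_T$ by Lemma 6(4).

Start with a position of degree $k\ge1$ and with $x=o$. Repeatedly play a node $a\in T$ with $c_a(x)$ minimal, and replace $x$ by $\pi_ax$. By Lemma 3, on reaching degree $j\ge1$ we have
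$$
\widetilde H_j(L_T)\ne0,\qquad c_t(x)>k-j+1\quad\text{for all }t\in T. \tag{3}
$$

Take $j=1$. Suppose no node of $T$ has two neighbours in $T$. Then every missing face in $T$ is an isolated edge of the diagram of $T$, and by Lemma 6(5) there is at most one. So $L_T$ is contractible or consists of two points, contrary to (3). Lemma 5(2) therefore applies and gives $k<8\kappa^2$, that is, $k\le\lceil8\kappa^2\rceil-1$.

Now suppose also that $W$ has no parabolic elements. Then every face is spherical. Indeed, if $m_{st}=\infty$ and $\{s,t\}\in L$, then $st$ has infinite order and preserves a horosphere, so it is parabolic. Thus $L$ is the clique complex of the *commutation graph*, in which distinct commuting nodes are joined. By Lemma 6(5), this graph has no induced $4$-cycle.

We may assume $k\ge2$, and we take $j=2$ in (3). By Lemma 8(2), there are noncommuting $v,w\in T$. The link of $v$ in $L_T$ has nonzero $H_1$, by the proof of Lemma 8(3). A shortest homologically nontrivial cycle in this link is induced and is not a triangle, so it has length at least $5$.

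If its length is at least $6$, it contains three pairwise noncommuting nodes. Suppose its length is $5$. Any two of its nodes that commute with $w$ commute with each other, since otherwise they would form an induced $4$-cycle with $v$ and $w$. So at least three of its nodes do not commute with $w$, and two of these do not commute with each other.

In either case $T$ contains a triangle of $\infty$-edges. Lemma 5(3) and (3) give $k-1<4\kappa^2$, that is, $k\le\lceil4\kappa^2\rceil$. This completes the proof of Theorem 7. ∎

## 5. Proof of Theorem 1

By universal coefficients, Theorem 7 gives $\widetilde H^j(L(J,T);\mathbb Z)=0$ for $j>D$.

We use integral sheaf cohomology, and write $H_c^*$ for compact supports [Br]. If $Z$ is closed in a locally compact space $Y$, there is an exact sequence
$$
H^j_c(Y\setminus Z)\to H^j_c(Y)\to H^j_c(Z)\to H_c^{j+1}(Y\setminus Z). \tag{4}
$$
By Alexandroff's theorem, a finite-dimensional compact metric space has covering dimension equal to its integral cohomological dimension [Dr]. To prove $\dim\Lambda\le D$, it therefore suffices to show that $H_c^j(G)=0$ for every open $G\subset\Lambda$ and every $j>D$.

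### 5.1 Points of the closed chamber

For $p\in\overline C$ let $S_p=\{s\in S:sp=p\}$. Call $p$ a *cusp* if $S_p$ is not spherical. By Lemma 6(2) there are finitely many cusps, and they lie in $\Lambda$.

Suppose instead that $J=S_p$ is spherical. Choose a $W_J$-invariant open neighbourhood $E$ of $p$ in $\overline M$ lying on the positive side of $\overline H_u$ for all $u\in S\setminus J$. The finite group $W_J$ can move any point of $\overline M$ to the closed positive side of all $\overline H_s$ with $s\in J$. (For a point of $M$, minimize the distance to $o$ over its orbit; then take limits.) Hence $E\subset W_J\overline C$.

It follows that $E$ meets $w\overline C$ only for $w\in W_J$. So $p\notin\Lambda$, the stabilizer of $p$ is $W_J$, and $p$ is the only point of its orbit in $\overline C$.

### 5.2 Small half-spaces

Let $\xi\in\partial M\setminus W\overline C$. The ray from $o$ to $\xi$ crosses infinitely many mirrors, since otherwise it would eventually stay in one chamber. Each crossing is transverse, so $\xi$ lies in the open half-space beyond that mirror.

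By local finiteness, the distances from $o$ to these half-spaces tend to infinity. They are convex and $K\le-1$, so the angles they subtend at $o$ tend to zero. They therefore form a neighbourhood basis of $\xi$. Each contains a point of $Wo$, so $\xi\in\Lambda$.

### 5.3 Strata of the complement of the limit set

For spherical $J$ put
$$\sigma_J=\{p\in\overline C:S_p=J\}=F_J\setminus\bigcup_{s\notin J}F_{J\cup\{s\}}.$$
By Lemma 6(1) and (2), every nonempty intersection of the compact sets $F_{J\cup\{s\}}$ is contractible, and their nerve is $\operatorname{lk}J$. The set $F_J$ is also contractible. Leray's nerve theorem for finite closed covers gives
$$
H_c^{j+1}(\sigma_J)\cong\widetilde H^{j}(\operatorname{lk}J)=0\qquad(j>D). \tag{5}
$$

By §§5.1–5.2, the translates $w\sigma_J$ form a locally finite partition of $X=\overline M\setminus\Lambda$. We call them *strata*. The union $X_i$ of the strata with $|J|\ge i$ is closed in $X$, and $X_i\setminus X_{i+1}$ is the topological disjoint union of the strata with $|J|=i$.

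A stratum lies in one closed chamber, and all its points have the same stabilizer. So for each mirror $H$, it lies either in $\overline H$ or in one of the two open half-spaces.

### 5.4 The dimension of the limit set

Let $\mathcal O$ be the family of intersections of finitely many (at least one) open half-spaces that are bounded by mirrors and do not contain $o$. Take $O\in\mathcal O$.

The compact set $\overline M\setminus O$ is star-shaped about $o$, so $H_c^*(O)=H^*(\overline M,\overline M\setminus O)=0$. The set $O\setminus\Lambda$ is a union of strata. Applying (4) and (5) to the finite filtration $O\cap X_i$ gives $H_c^{j+1}(O\setminus\Lambda)=0$ for $j>D$. Another application of (4) gives
$$H_c^j(O\cap\Lambda)=0\qquad(j>D).$$

The family $\mathcal O$ is closed under finite intersections. The Mayer–Vietoris sequence
$$H_c^j(G_1)\oplus H_c^j(G_2)\to H_c^j(G_1\cup G_2)\to H_c^{j+1}(G_1\cap G_2)$$
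and induction extend this vanishing to finite unions of sets $O\cap\Lambda$. Direct limits extend it to arbitrary unions.

Now let $G\subset\Lambda$ be open, and let $G'$ be the union of all sets $O\cap\Lambda$ contained in $G$. By §§5.1–5.2, $G\setminus G'$ consists of translates of cusps. It is a countable locally compact metric space, so its compactly supported cohomology vanishes in positive degrees. By (4), $H_c^j(G)=0$ for $j>D$. Hence $\dim\Lambda\le D$.

### 5.5 Virtual cohomological dimension

Let $N\subset L$ be the complex of spherical subsets. Davis's formula [D, Cor. 8.5.5] states that
$$
\operatorname{vcd}W=\max\{j+1:\ \widetilde H^j(N_{S\setminus J};\mathbb Z)\ne0\text{ for some spherical }J\}.
$$

Every non-spherical face of $L$ lies in $S_p$ for exactly one cusp $p$, and $L_{S_p}$ is a simplex. So for $T\subset S$, the chain complex of the pair $(L_T,N_T)$ splits over the cusps. Over any field, and for $j\ge0$,
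$$H_{j+1}(L_T,N_T)\cong\bigoplus_p\widetilde H_j(N_{T\cap S_p}).$$

By Lemma 6(3), each component of $T\cap S_p$ is spherical or affine. If some component is spherical, then $N_{T\cap S_p}$ is a cone. Otherwise it is a join of boundaries of simplices, hence a sphere of dimension $q-1$, where $W_{T\cap S_p}$ is virtually $\mathbb Z^q$. In that case $q\le r$.

Theorem 7 and the exact sequence of the pair now give $\widetilde H_j(N_T)=0$ over every field for $j>\max(D,r-1)$. Universal coefficients and Davis's formula give $\operatorname{vcd}W\le\max(D+1,r)$. This proves Theorem 1. Corollary 2 is the case $\kappa=1$. ∎
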